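# Topology and the Delocalization of Charge in Interacting Landau Levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider interacting electrons in a single disordered Landau level, where exact diagonalization indicates that many-body localization (MBL) does not survive the thermodynamic limit. We prove that the charge cannot be localized. At infinite temperature, for any partial filling, any nonzero white noise disorder and any short-range interaction, the time-averaged mean-square displacement of the charge grows at least as $\sqrt{\log t}$. On a torus of side $L$, the charge localization length read off from the remnant imbalance diverges with $L$, uniformly in the disorder strength once that exceeds the interaction. We then turn to general bands, including Hofstadter subbands, and obtain the same bound on the displacement with a coefficient proportional to the Chern number. No perturbation theory, single-particle critical exponent or integral of motion is assumed.

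## 1. Introduction

Anderson's discovery that disorder can stop a particle from diffusing [1] was extended to interacting systems almost fifty years later [2]. The resulting MBL phase is described by quasi-local integrals of motion [3]. Quantum information spreads slowly through it, while charge moves only a bounded distance. Its ac conductivity is expected to vanish as $\omega^\alpha$ with $\alpha>1$ [4], which makes it a dielectric.

Topology has long been known to oppose localization [5]. For non-interacting electrons, Bellissard, van Elst and Schulz-Baldes showed that the localization length diverges where the Hall conductance changes [6]. Germinet, Klein and Schenker obtained power-law bounds on high moments of the position in random Landau Hamiltonians [7], and Panati, Rojas-Molina and Rossi recently treated Chern insulators whose gaps are closed by disorder [8]. These proofs use the index of a single-particle Fermi projector, which is unavailable once the electrons interact.

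For interacting electrons, Nandkishore and Potter argued that resonances among the critical single-particle states destroy MBL [9]. Potter and Vishwanath argued that chiral phases are incompatible with the commuting structure of an MBL Hamiltonian [10]. Kapustin and Fidkowski proved that local commuting-projector Hamiltonians have zero Hall conductance [11]. These last two obstructions concern exact integrals of motion and give no bound on transport.

The direct evidence is numerical [12, 13] and is collected by Bhatt and Krishna [14]. For tori holding a few electrons, the disorder needed to reach Poisson statistics in the lowest Landau level (LLL) rises steeply with size. A topological subband also loses the memory of a charge imbalance much more readily than a trivial one. Bhatt and Krishna conclude that MBL is absent from the LLL in the thermodynamic limit.

In this paper we prove this conclusion for their Hamiltonian, in the form of a quantitative lower bound on the motion of charge. To our knowledge it is the first such bound for an interacting Chern band. The proof rests on two facts. A slowly varying potential drives a Hall current fixed by the Chern number. The dynamics inside a light cone, however, cannot detect the mean of the potential over that cone. Each range of length scales therefore makes an independent contribution to the displacement.

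Several tools come from elsewhere. Shifting the mean of the disorder is the idea behind the Harris and Chayes–Chayes–Fisher–Spencer bounds [15]. Variational resolvent bounds were developed for superdiffusion [16], where $\sqrt{\log t}$ also arises for drift in a random stream function [17]. Bilinear trial observables appear in Prosen's bound on diffusion [18]. Our locality estimate uses the self-avoiding path method [19]. Our bound on the conductivity at finite wave vector combines causality with positivity, in the spirit of [20].

## 2. The lowest Landau level and its charge dynamics

### 2.1 The projected Hamiltonian

Set $\hbar=l_B=1$ and let $\psi(\mathbf r)$ be the electron field projected to the LLL. The model of [12, 14] is

$$
H=\int d^2r\,V(\mathbf r)\,\psi^\dagger\psi+H_{\rm int},\qquad 
H_{\rm int}\propto V_c\int d^2r\sum_{a=1,2}(\psi\,\partial_a\psi)^\dagger(\psi\,\partial_a\psi). \tag{1}
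$$

Here $V$ is Gaussian white noise with $\mathbb E\,V(\mathbf r)V(\mathbf r')=W^2\delta(\mathbf r-\mathbf r')$, and $H_{\rm int}$ is the Haldane $V_1$ pseudopotential. We measure energies in units of $\max(W,|V_c|)$. Thus $0<W\le1$, and $W=1$ covers every case in which the disorder exceeds the interaction.

In the infinite-temperature state $\langle\cdot\rangle$, each orbital is occupied independently with probability $\nu\in(0,1)$. We write $\langle A;B\rangle=\langle A^\dagger B\rangle-\langle A^\dagger\rangle\langle B\rangle$.

### 2.2 Measures of charge localization

Divide the plane into square cells $x\in\mathbb Z^2$, of any side $a_0\in[\frac12,1]$, and let $n_x$ be the projected charge in cell $x$. The mean-square displacement of the charge is

$$
\Delta(t)=\sum_x(x_1^2+x_2^2)\,[S(x,t)-S(x,0)],\qquad S(x,t)=\mathbb E\langle n_x(t);n_0\rangle. \tag{2}
$$

In the standard picture of MBL, $n_x$ differs from a conserved density by the divergence of a quasi-local polarization. Then $\Delta(t)$ is the variance per cell of the change in that polarization. It stays bounded, however far quantum information spreads.

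The second measure is the remnant imbalance of [13, 14]. Take $N_e$ electrons on a square torus of side $L$ with $N_\Phi=L^2/2\pi$ flux quanta. Let ${\rm tr}_N$ be the normalized trace over $N$-electron states, and define

$$
M=\int d^2r\,\cos\frac{2\pi r_1}{L}\,\psi^\dagger\psi,\qquad M_0={\rm tr}_{N_e}M^2,\qquad M_\infty=\lim_{T\to\infty}\frac1T\int_0^T{\rm tr}_{N_e}[M(t)M]\,dt .
$$

If charges move only a distance $\xi_{\rm loc}$, the relaxed fraction $1-M_\infty/M_0$ is of order $\xi_{\rm loc}^2/L^2$. So $L^2(1-M_\infty/M_0)$ measures the squared localization length of the charge.

### 2.3 Absence of charge localization

**Theorem 1.** *There are constants $c,c'>0$, independent of $W$, $V_c$, $\nu$ and $a_0$, such that for all $t\ge1$*

$$
\frac1t\int_0^t\Delta(s)\,ds\ \ge\ c\,\nu(1-\nu)\,W\sqrt{\log t}-c' .
$$

**Theorem 2.** *Fix $\nu_0\in(0,\frac12)$. There are constants $c,c'>0$, depending only on $\nu_0$, such that for all sufficiently large $L$ and all $\nu_0\le N_e/N_\Phi\le1-\nu_0$*

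$$
L^2\;\mathbb E\Big[1-\frac{M_\infty}{M_0}\Big]\ \ge\ c\,W\sqrt{\log L}-c' .
$$

Since $W=1$ throughout the strongly disordered regime, raising the disorder does not weaken either bound.

## 3. Models of Chern bands

### 3.1 A general band model

Let the one-particle space be a direct sum over cells $x\in\mathbb Z^2$, with cell projectors $1_x$ and an action of (magnetic) lattice translations. Put $|x|=\max(|x_1|,|x_2|)$ and $B(y,r)=\{x:|x-y|\le r\}$. The second quantization $d\Gamma(A)$ of a one-particle operator has norm at most the trace norm of $A$.

A Chern band has no exponentially localized basis. We therefore define supports in the fermion algebra of the whole one-particle space. An operator $A$ is *centred at $y$ with amplitude $K$* if $A=\sum_{r\ge0}A_r$, where $A_r$ conserves particle number, is supported in $B(y,r)$, and satisfies $\|A_r\|\le Ke^{-\mu r}$.

We make three assumptions.

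1. The band projector $P$ is translation invariant, and $\|1_xP1_y\|_{\rm HS}\le Ce^{-\mu|x-y|}$.
2. The cell charges are $n_x=d\Gamma(P\chi_xP)$. The functions $\chi_x\ge0$ are translates of one another, sum to $1$, and obey $\|\chi_x1_y\|\le Ce^{-\mu|x-y|}$.
3. The Hamiltonian is
$$
H=\sum_xh_x,\qquad h_x=w\,\xi_x\,n_x+u_x,\qquad 0<w\le2 . \tag{3}
$$
The $\xi_x$ are independent standard Gaussians. The self-adjoint term $u_x$ is the translate of $u(\zeta_x)$, where the $\zeta_x$ are i.i.d. and independent of $\xi$. It is centred at $x$ with an amplitude $K(\zeta_x)$ whose moments are all finite. It conserves the band charge: $\sum_y[u_x,n_y]=0$.

The terms $u_x$ hold the dispersion, the interaction and any further disorder. Below, $C$ and $c$ denote positive constants that depend only on the bounds in these assumptions. The rate $\mu$ may be decreased finitely many times.

We take $\langle\cdot\rangle$ to be the quasi-free state with covariance $\nu\,\mathbb 1$ on the whole space. On band operators it is the state of Sec. 2.1. It is a trace on number-conserving operators, it factorizes over disjoint sets of cells, and

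$$
\langle d\Gamma(A);d\Gamma(B)\rangle=\nu(1-\nu)\,{\rm Tr}\,A^\dagger B. \tag{4}
$$

With $X_a=\sum_xx_a\chi_x$, the Chern number is [6]

$$
{\rm Ch}=2\pi i\;{\rm Tr}\,\chi_0\,P\big[[X_1,P],[X_2,P]\big]P . \tag{5}
$$

In units of the cell, $X_a$ differs from the true coordinate by a bounded periodic function, which does not change this trace.

**Theorem 3.** *Under assumptions 1–3, for all $t\ge1$,*

$$
\frac1t\int_0^t\Delta(s)\,ds\ \ge\ c\,|{\rm Ch}|\,\nu(1-\nu)\,w\sqrt{\log t}-C .
$$

The condition ${\rm Ch}\ne0$ is needed for divergence. The lattice Anderson model satisfies assumptions 1–3 with $P=1$, and its $\Delta(t)$ is bounded at strong disorder [21]. Disorder is needed as well, because at $W=0$ the Hamiltonian (1) conserves the centre of mass of the guiding centres.

### 3.2 The Landau level and its subbands

For the LLL, the kernel of $P$ is smooth with Gaussian decay, and $|{\rm Ch}|=1$. Take $\chi_x=1_x$ and split the white noise into its cell averages and a remainder:

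$$
V=\frac W{a_0}\sum_x\xi_x1_x+V^\perp .
$$

The restrictions $\zeta_x=1_xV^\perp$ are independent of each other and of $\xi$. Let $u_x$ be the integral over cell $x$ of $V^\perp\psi^\dagger\psi$ and of the interaction density.

The interaction part is centred at $x$ with bounded amplitude. For $\mathbf r$ in cell $x$, so are $\psi^\dagger\psi(\mathbf r)$ and its first two derivatives in $\mathbf r$. The disorder part is therefore centred at $x$ with amplitude at most $C\|\zeta_x\|_{H^{-2}}$. This Sobolev norm of white noise has Gaussian tails.

Thus (3) holds with $w=W/a_0$, and Theorem 1 is a special case of Theorem 3. Any bounded, exponentially decaying pair potential can be added to $u_x$ in the same way.

The topological Hofstadter subband of [14] is also covered. Choose the cells to be those of the periodic potential. The subband is isolated, so its projector decays exponentially. Its kernel is smooth because its range lies in the LLL. The Gaussian-correlated disorder used there is white noise convolved with a normalized Gaussian $\rho$. We split the white noise as above and take $\chi_x=\rho*1_x$.

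### 3.3 The current

We need a current that depends on $\xi$ only through its differences. Write $\nabla_af(y)=f(y+e_a)-f(y)$. Let $\gamma_a(y;z,x)$ be the signed indicator of the bond $(y,y+e_a)$, averaged over the two L-shaped paths from $z$ to $x$. It is odd under $z\leftrightarrow x$, and

$$
f(x)-f(z)=\sum_{y,a}\gamma_a(y;z,x)\nabla_af(y).
$$

For $\hat f=\sum_xf(x)\chi_x$ it follows that

$$
[\hat f,P]=\sum_{y,a}\nabla_af(y)\,\Gamma_a(y),\qquad \Gamma_a(y)=\sum_{x,z}\gamma_a(y;z,x)\,\chi_xP\chi_z .
$$

In particular $\sum_y\Gamma_a(y)=[X_a,P]$. Since $\hat\xi$ and $\hat f$ commute, $[P\hat\xi P,P\hat fP]=P[[\hat\xi,P],[\hat f,P]]P$. For $n(f)=\sum_xf(x)n_x$ we obtain the continuity equation

$$
i[H,n(f)]=\sum_{y,a}\nabla_af(y)\,j_a(y), \tag{6}
$$

with the self-adjoint current

$$
j_a(y)=iw\sum_{y',b}\nabla_b\xi(y')\,d\Gamma\big(P[\Gamma_b(y'),\Gamma_a(y)]P\big)+i\sum_{z,x}\gamma_a(y;z,x)\,[u_z,n_x]. \tag{7}
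$$

Every term in (7) conserves the band charge. Each is centred at $y$, with an amplitude that decays exponentially in the distance of its indices from $y$.

## 4. Results

### 4.1 Locality

Call the differences $\xi_z-\xi_{z'}$ and the variables $\zeta_z$, for $z,z'\in B$, the *local data* in $B$. The mean of $\xi$ over $B$ is not part of the local data. For a random operator, $\|A\|_p$ denotes the $L^p$ norm of $\|A\|$.

**Lemma 1.** *The infinite-volume dynamics exists almost surely. There are $m>0$ and $v\ge1$ with the following property. If $A$ is $n_y$ or $j_a(y)$ and $R\ge0$, there is a number-conserving operator $A^R(t)$, supported in $B(y,R)$ and determined by the local data there, such that*

$$
\|A^R(t)\|_4\le C,\qquad \|A(t)-A^R(t)\|_4\le Ce^{-m(R-v|t|)} .
$$

*Proof.* **Step 1: a commutator bound.** Let $H'$ be a finite sum of terms centred at sites $z$ with amplitudes $K_z$. Suppose that for each $p$ there is a constant $a_p$ with

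$$
\|K_{z_1}\cdots K_{z_n}\|_p\le a_p^{\,n}\quad\text{whenever no site is listed more than twice.} \tag{8}
$$

Write $\alpha'_t$ for the evolution under $H'$. We claim that, for $A$ and $O$ centred at $y$ and $z$ with amplitudes $K_A$ and $K_O$,

$$
\|[\alpha'_t(A),O]\|\le K_AK_O\,\Xi,\qquad \|\Xi\|_p\le C_p\,e^{-\mu|y-z|/4+C_p|t|}. \tag{9}
$$

Split $H'$ into self-adjoint blocks $h_Z$ supported on the balls $Z=B(z',r)$. First let $A$ and $O$ have disjoint supports $Z_0$ and $Y$, and take $t>0$. Let $H''$ be $H'$ with all blocks meeting $Z_0$ deleted. Then $\alpha_t'(A)=UAU^\dagger$ with $U=e^{iH't}e^{-iH''t}$. Differentiating $UOU^\dagger$ gives

$$
\|[\alpha'_t(A),O]\|\le2\|A\|\,\|[U,O]\|\le2\|A\|\sum_{Z\cap Z_0\ne\emptyset}\int_0^t\|[\alpha''_s(h_Z),O]\|\,ds .
$$

Iterate, stopping when a block meets $Y$. The result is

$$
\|[\alpha'_t(A),O]\|\le2\|A\|\|O\|\sum_n\frac{(2t)^n}{n!}\sum_{Z_1,\dots,Z_n}\prod_i\|h_{Z_i}\| .
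$$

The inner sum runs over chains from $Z_0$ to $Y$ in which consecutive balls meet and non-consecutive balls are disjoint. No centre occurs more than twice in such a chain, so (8) applies.

Now sum over the blocks of $A$ and $O$ as well. The radii in a chain, including those of $Z_0$ and $Y$, add up to at least $|y-z|/2$. Half of each factor $e^{-\mu r_i}$ therefore yields $e^{-\mu|y-z|/4}$. Given the radii, there are at most $(2r_{i-1}+1)^2(2r_i+1)^2$ choices for the $i$th centre. The remaining sum is bounded by $C\exp(2ta_p\Sigma)$, where $\Sigma=\sum_r(2r+1)^4e^{-\mu r/2}$. This proves (9).

The terms $h_z$ have i.i.d. amplitudes, so they satisfy (8). By (9) and Duhamel's formula, the evolutions generated by $H_\Lambda=\sum_{z\in\Lambda}h_z$ converge almost surely as the box $\Lambda$ grows. The convergence is in norm on local operators and is uniform on bounded time intervals.

**Step 2: removing the mean.** For bounded $R$ we may take $A^R=0$, so let $R$ be large. Let $B=B(y,R/2)$, let $\bar\xi$ be the mean of $\xi$ over $B$, and put

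$$
H'=\sum_{z\in B}\big[w(\xi_z-\bar\xi)n_z+u_z\big].
$$

This depends only on the local data. It also satisfies (8). Indeed, a list in (8) has $n\le2|B|$, so $\|\bar\xi\|_{2pn}\le\sqrt{2pn/|B|}\le2\sqrt p$. Expanding the product and applying Hölder's inequality then gives (8).

Obtain $\tilde A$ from $A$ by dropping the terms of (7) that involve disorder outside $B$. If $A=n_y$, put $\tilde A=A$. Then $\|A-\tilde A\|_4\le Ce^{-cR}$.

Both $H'$ and $\tilde A$ conserve the band charge. Hence

$$
\sum_{z\in B}[n_z,\alpha'_s(\tilde A)]=-\sum_{z\notin B}[n_z,\alpha'_s(\tilde A)].
$$

For $\Lambda\supset B$ we have $H_\Lambda-H'=\sum_{z\in\Lambda\setminus B}h_z+w\bar\xi\sum_{z\in B}n_z$. Duhamel's formula now gives

$$
\|\tilde A(t)-\alpha'_t(\tilde A)\|\le\int_0^{t}ds\sum_{z\notin B}\Big(\|[h_z,\alpha'_s(\tilde A)]\|+w|\bar\xi|\,\|[n_z,\alpha'_s(\tilde A)]\|\Big).
$$

By (9) and Hölder's inequality, the $L^4$ norm of the right side is at most $Ce^{-cR+Ct}$.

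**Step 3: truncation.** Delete the blocks of $H'$ with radius above $R/2$ and the blocks of $\tilde A$ with radius above $R$. Let $A^R(t)$ be the truncated operator evolved by the truncated Hamiltonian. Duhamel's formula bounds the additional error by $C(1+t)R^2e^{-cR}$. Negative times are treated in the same way. ∎

Choose approximants of radius $|x|/3$, whose supports are disjoint. For charges or currents $A_x$ and $A'_0$ this gives

$$
\big\|\langle A_x(t);A'_0(t')\rangle\big\|_2\le C\min\Big\{1,\ e^{-m(|x|/3-v\max(|t|,|t'|))}\Big\}. \tag{10}
$$

### 4.2 The current spectrum at finite wave vector

Consider the stationary fields $A(x)$ spanned by time-evolved charges and currents, possibly multiplied by finite-range linear functions of $\xi$. By (10),

$$
\langle\!\langle A,B\rangle\!\rangle=\sum_x\mathbb E\langle A(x);B(0)\rangle
$$

converges. It is the covariance per cell of the spatial sums of $A$ and $B$, so it is positive semidefinite. It defines a Hilbert space, with norm $\|\cdot\|_*$, in which a field and its translates are the same vector. Time evolution acts as a strongly continuous unitary group $U_t=e^{it\mathcal L}$. We write $\dot A=i\mathcal LA$.

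The real function $\Phi(x,t)=\sum_a\mathbb E\langle j_a(x,t);j_a(0,0)\rangle$ is positive definite. There are therefore positive measures $\sigma_k$ with

$$
\sum_xe^{-ik\cdot x}\Phi(x,t)=\int e^{i\omega t}\sigma_k(d\omega).
$$

The measure $\sigma_0$ is the spectral measure of the total current. Up to a constant, it is the high-temperature limit of the ac conductivity multiplied by the temperature. Define

$$
I_k(\eta)=\int\frac{\sigma_k(d\omega)}{\omega^2+\eta^2},\qquad I(\eta)=I_0(\eta).
$$

By (6), $n_x(t)-n_x$ is minus the lattice divergence of $\int_0^tj(x,s)\,ds$. Fourier transform the covariance of each side, and compare the terms of order $k_a^2$ using $S(x,-t)=S(-x,t)$. This gives

$$
\sum_xx_a^2\,[S(x,t)-S(x,0)]=\Big\|\int_0^tU_sj_a\,ds\Big\|_*^2 . \tag{11}
$$

Hence $\Delta(t)=\int2\omega^{-2}(1-\cos\omega t)\,\sigma_0(d\omega)$. Since $1-\frac{\sin u}u\ge\frac{u^2}{6(1+u^2)}$,

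$$
\frac1t\int_0^t\Delta(s)\,ds\ge\tfrac13\,I(1/t). \tag{12}
$$

The next lemma, a Harnack-type inequality, controls the current at wave vector $k$ by the uniform current.

**Lemma 2.** *For all $\eta>0$ and all $k\in[-\pi,\pi]^2$, of Euclidean length $|k|$,*

$$
I_k(\eta)\le C\,(1+|k|/\eta)^4\,[I(\eta)+1].
$$

*Proof.* Let $k\neq0$. Put $s=k\cdot x/|k|$, $v'=12v$ and $t_\pm=t\pm s/v'$. Define

$$
\Psi(x,t)=e^{-\eta|t_+|/2}\,e^{-\eta|t_-|/2}=e^{-\eta\max(|t|,\,|s|/v')} .
$$

In the variables $t_\pm$, the Fourier transform of $\Psi$ is $\lambda(p_+)\lambda(p_-)$, where $\lambda(p)=\eta/(p^2+\eta^2/4)$. Multiplying $\Psi$ by $e^{-ik\cdot x}$ shifts the two arguments by $\pm v'|k|/2$. The triangle inequality gives

$$
\lambda(p\pm v'|k|/2)\le(1+v'|k|/\eta)^2\,\lambda(p).
$$

So $(Q-e^{-ik\cdot x})\Psi$ is positive definite for $Q=(1+v'|k|/\eta)^4$. Its product with $\Phi$ is positive definite and integrable, and thus has a nonnegative integral:

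$$
\sum_x\int dt\,e^{-ik\cdot x}\,\Psi\Phi\le Q\sum_x\int dt\,\Psi\Phi . \tag{13}
$$

The function $\Psi$ differs from $e^{-\eta|t|}$ only where $|s|>v'|t|$, and there by at most $2\eta|x|/v'$. In that region $v|t|<|x|/6$, so (10) gives $|\Phi|\le Ce^{-m|x|/6}$. Replacing $\Psi$ by $e^{-\eta|t|}$ therefore changes each of the two sums in (13) by at most $C\eta$. After the replacement they equal $2\eta I_k(\eta)$ and $2\eta I(\eta)$. ∎

### 4.3 A trial observable at each length scale

Let $R$ run through $4^3,4^4,\dots$, and put $T=R/(32v)$. Fix a smooth function $\varphi$ equal to $1$ on $[-1,1]^2$ and to $0$ outside $[-2,2]^2$. Define

$$
f(z)=z_2\,\varphi(z/R),\qquad F(x)=\sum_zf(z-x)\,\xi_z,\qquad b_R(x)=F(x)\,\frac1T\int_0^Tn_x(t)\,dt .
$$

The gradient of $F$ is

$$
G_a(x)=\nabla_aF(x)=\sum_zg_a(z-x)\,\xi_z,\qquad g_a(z)=f(z-e_a)-f(z).
$$

The kernel $g_a$ is bounded, is supported in $B(0,2R+1)$, and sums to zero. Its second differences are $O(R^{-2})$. Most importantly, $g_a$ is constant on $B(0,R-1)$. Uncorrelated jointly Gaussian variables are independent, so we have the following property.

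> **(I)** For any set $B$, the variables $G_a(x)$ with $B\subset B(x,R-1)$ have mean zero and are jointly independent of the local data in $B$.

Summation by parts in (6) gives two identities in the Hilbert space:

$$
\dot b_R=\sum_aG_a\,\bar j_a,\qquad \bar j_a=\frac1T\int_0^Tj_a(t)\,dt, \tag{14}
$$

$$
b_R=Fn+\sum_aG_a\int_0^T\Big(1-\frac tT\Big)j_a(t)\,dt . \tag{15}
$$

**Lemma 3.** *Let $\kappa=-w\,\nu(1-\nu)\,{\rm Ch}/2\pi$. Then*

- *(a)* $\ |\langle\!\langle j_1,b_R\rangle\!\rangle-\kappa|\le Ce^{-cR}$;
- *(b)* $\ |\langle\!\langle\dot b_{R'},\dot b_R\rangle\!\rangle|\le Ce^{-cR}$ *for* $R'<R$;
- *(c)* $\ \|\dot b_R\|_*^2\le C\,[I(1/T)+1]$;
- *(d)* $\ \|b_R\|_*\le CR^2$.

*Proof.* For $|t|,|t'|\le T$, consider the random variable $Y(x)=\langle j_a(x,t);j_b(0,t')\rangle$.

If $|x|>R/4$, then (10) gives $\|Y(x)\|_2\le Ce^{-m|x|/5}$. If $|x|\le R/4$, apply Lemma 1 with radius $R/16$. It shows that $Y(x)$ lies within $Ce^{-mR/32}$, in $L^2$, of a function of the local data in $B(0,5R/16)$.

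We have $\|G_a\|_4\le CR$, and the sums and time integrals below contribute only powers of $R$. At a cost $Ce^{-cR}$ we may therefore discard the terms with $|x|>R/4$ and replace the others by their local approximants.

(a) The second term of (15) contributes integrals of $\mathbb E[G_b(0)Y(x)]$. After the replacement these vanish by (I).

The first term contributes $\sum_x\mathbb E[F(0)\langle j_1(x);n_0\rangle]$. The $u$-dependent part of (7) is independent of $\xi$ and drops out. For the other part, use (4) and $\mathbb E[F(0)\nabla_b\xi(y')]=\nabla_bf(y')$. The result is

$$
iw\,\nu(1-\nu)\sum_{y',b}\nabla_bf(y')\;{\rm Tr}\,\chi_0\,P\big[\Gamma_b(y'),[X_1,P]\big]P .
$$

The trace decays exponentially in $|y'|$. The factor $\nabla_bf$ is bounded and equals $\delta_{b2}$ on $B(0,R-1)$. Up to $Ce^{-cR}$, the expression is therefore

$$
iw\,\nu(1-\nu)\,{\rm Tr}\,\chi_0P\big[[X_2,P],[X_1,P]\big]P,
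$$

which equals $\kappa$ by (5).

(b) Let $G'$ be the gradient field at scale $R'\le R/4$. By (14) we must estimate $\mathbb E[G'_a(x)\,G_b(0)\,Y(x)]$. The coefficients of $G'_a(x)$ sum to zero, so it is a function of the local data in $B(x,2R'+1)$. For $|x|\le R/4$ this ball lies inside $B(0,R-1)$. After the replacement, (I) shows that $G_b(0)$ is independent of both other factors. The expectation vanishes.

(c) For $|x|\le R/4$, the ball $B(0,5R/16)$ lies inside both $B(0,R-1)$ and $B(x,R-1)$. By (I), the expectation in $\|\dot b_R\|_*^2$ factorizes. Undoing the replacement, we get

$$
\|\dot b_R\|_*^2=\sum_{x,a,b}\mathbb E[G_a(x)G_b(0)]\;\mathbb E\langle\bar j_a(x);\bar j_b(0)\rangle+O(e^{-cR}).
$$

The Fourier transforms of the two factors are positive semidefinite $2\times2$ matrices. The first has trace $\sum_a|\hat g_a(k)|^2$. The second has trace

$$
\int\frac{\sin^2(\omega T/2)}{(\omega T/2)^2}\,\sigma_k(d\omega)\le\frac5{T^2}\,I_k(1/T).
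$$

Parseval's identity and Lemma 2 bound the sum by

$$
\frac C{T^2}\,[I(1/T)+1]\int_{[-\pi,\pi]^2}d^2k\,(1+T|k|)^4\sum_a|\hat g_a(k)|^2 .
$$

The integral is at most $C\sum_{z,a}\big(g_a^2+T^4|\nabla\nabla g_a|^2\big)\le CR^2$. Since $R/T=32v$, this proves (c).

(d) By unitarity, $\|b_R\|_*^2\le\|Fn\|_*^2\le C\sum_zf(z)^2\le CR^4$. ∎

### 4.4 Divergence of the mean-square displacement

*Proof of Theorem 3.* Let $\eta$ be small. Let $b$ be the sum of the $b_R$ over the allowed scales $R\le\eta^{-1/2}$. The number $\mathcal N$ of these scales is at least $c\log(1/\eta)$.

At each of them $1/T\ge\eta$, so $I(1/T)\le I(\eta)$. Lemma 3 then gives

$$
|\langle\!\langle j_1,b\rangle\!\rangle|\ge|\kappa|\mathcal N-C,\qquad \eta\|b\|_*\le C,\qquad \|\dot b\|_*^2\le C\mathcal N\,[I(\eta)+1].
$$

Insert $(\eta^2+\mathcal L^2)^{\mp1/2}$ on the two sides of the inner product and apply the Cauchy–Schwarz inequality:

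$$
|\langle\!\langle j_1,b\rangle\!\rangle|^2\le I(\eta)\,\big(\eta^2\|b\|_*^2+\|\dot b\|_*^2\big)\le C\mathcal N\,[I(\eta)+1]^2 .
$$

Therefore

$$
I(\eta)\ge c\,|\kappa|\sqrt{\log(1/\eta)}-C . \tag{16}
$$

Together with (12), this proves the theorem for large $t$. Enlarging $C$ covers the remaining $t\ge1$. ∎

**Corollary.** *If ${\rm Ch}\ne0$, then $\int\omega^{-2}\sigma_0(d\omega)=\infty$, and*

$$
\limsup_{\omega\downarrow0}\frac{\sqrt{\log(1/\omega)}}{\omega^2}\;\sigma_0([-\omega,\omega])\ge c\,|\kappa| .
$$

*Proof.* The first statement follows from (16). For the second, suppose the limit superior is less than $A$. Then

$$
I(\eta)=\int_0^\infty\frac{2s\,\sigma_0([-s,s])}{(s^2+\eta^2)^2}\,ds\le4A\sqrt{\log(1/\eta)}+O(1),
$$

and (16) bounds $A$ from below. ∎

The polarizability is thus infinite. No conductivity of order $\omega^\alpha$ with $\alpha>1$ is possible, which excludes both Mott's law and the MBL law of [4].

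### 4.5 The remnant imbalance

*Proof of Theorem 2.* Put $\nu=N_e/N_\Phi$, and divide the torus into $\ell\times\ell$ cells with $\ell=\lceil L\rceil$. Constants may now depend on $\nu_0$. By Theorem 1 there is a time $t\le L^{1/6}$ with

$$
\Delta(t)\ge cW\sqrt{\log L}-C. \tag{17}
$$

Put $\tau=1+t$.

**Step 1: from the plane to the torus.** The LLL kernel on the torus is a sum of magnetic translates of the planar kernel. In any square of side $L/2$, in a suitable gauge, the two kernels and their derivatives agree up to $O(e^{-cL})$.

The construction of Sec. 3.3, using shortest paths, and Lemma 1 hold on the torus with constants independent of $L$. By Duhamel's formula, the approximants of radius $\ell/16$ agree with the planar ones up to $O(e^{-cL})$.

Let $p(x)=\int_0^tj_1(x,s)\,ds$, and let $\Pi(y)=\mathbb E\langle p(y);p(0)\rangle$ be its planar covariance. At separations up to $\ell/16$, the torus covariance equals $\Pi$ up to $O(e^{-cL})$. At larger separations both are $O(e^{-cL})$.

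Take $f(x)=\cos(2\pi x_1/\ell)$, and define

$$
A=n(f)(t)-n(f)=\sum_x\nabla_1f(x)\,p(x).
$$

This operator is traceless in every particle-number sector. Summing over the centre of each pair of cells gives

$$
\mathbb E\langle A^2\rangle=2\ell^2\sin^2\frac\pi\ell\;\sum_y\cos\frac{2\pi y_1}\ell\;\Pi(y)+O(e^{-cL}).
$$

By (11) and rotation symmetry, $\sum_y\Pi(y)=\Delta(t)/2$. By (10), $\sum_yy_1^2|\Pi(y)|\le C\tau^6$. Hence

$$
\mathbb E\langle A^2\rangle\ge4\Delta(t)-C. \tag{18}
$$

**Step 2: fixing the particle number.** Let $\pi_N$ be the binomial weights of the state $\langle\cdot\rangle$, and put $\phi(N)=\mathbb E\,{\rm tr}_NA^2$. Then $\mathbb E\langle A^2\rangle=\sum_N\pi_N\phi(N)$.

For a number-conserving band operator $O$, define $\mathcal R(O)=\int d^2r\,\psi[O,\psi^\dagger]$. Cyclicity of the trace gives

$$
(N_\Phi-N)\,({\rm tr}_{N+1}O-{\rm tr}_NO)={\rm tr}_N\mathcal R(O). \tag{19}
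$$

The product rule gives

$$
\mathcal R(A^2)=A\,\mathcal R(A)+\mathcal R(A)\,A+\int d^2r\,[\psi,A][A,\psi^\dagger].
$$

We bound these terms using $|\nabla_1f|\le C/L$ and Lemma 1.

- We have $\|[A,\psi^\dagger(\mathbf r)]\|_2\le C\tau^3/L$, so the last term has expected norm at most $C\tau^6$.
- By (10), $\mathbb E\langle A^2\rangle\le C\tau^4$.
- The operator $\mathcal R(p(x))$ has $L^4$ norm at most $C\tau^3$, with exponentially small tails beyond distance $C\tau$ from $x$. By (19), $\mathcal R(A)$ has mean zero. Hence $\mathbb E\langle\mathcal R(A)^2\rangle\le C\tau^8$.

Apply (19) to $O=A^2$ and use the Cauchy–Schwarz inequality:

$$
\sum_N\pi_N\,(N_\Phi-N)\,|\phi(N+1)-\phi(N)|\le C\tau^6 .
$$

The sectors with $N_\Phi-N<\nu_0N_\Phi/2$ have total weight $O(e^{-cL^2})$, and $\phi\le CL^4$ everywhere. It follows that

$$
\sum_N\pi_N|\phi(N+1)-\phi(N)|\le C\tau^6/L^2 .
$$

The binomial distribution is log-concave, with its mode at $N_e$ and $\pi_{N_e}\ge c/L$. Its tail beyond any $N$, on the side away from $N_e$, is therefore at most $CL\,\pi_N$. Telescoping from $N_e$ gives

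$$
|\mathbb E\langle A^2\rangle-\phi(N_e)|\le CL\sum_N\pi_N|\phi(N+1)-\phi(N)|\le C\tau^6/L\le C. \tag{20}
$$

**Step 3: infinite time.** In any number sector, the variance of a one-body operator $d\Gamma(O)$ is at most ${\rm Tr}\,O^2$. The difference $M-n(f)$ is the projection of a function of size $O(1/L)$, so its variance is at most $CN_\Phi/L^2\le C$. Hence

$$
{\rm tr}_{N_e}(M(t)-M)^2\ge\tfrac12\,{\rm tr}_{N_e}A^2-C .
$$

Let $\bar M$ be the infinite-time average of $M$. It is conserved, and ${\rm tr}_{N_e}(M-\bar M)^2=M_0-M_\infty$. The triangle inequality gives

$$
{\rm tr}_{N_e}(M(t)-M)^2\le4(M_0-M_\infty).
$$

Combining these with (17), (18) and (20), we find

$$
\mathbb E(M_0-M_\infty)\ge cW\sqrt{\log L}-C .
$$

Finally, $M_0$ does not depend on the disorder. The mean of $M$ is $O(e^{-cL})$ and its variance is at most $N_\Phi$, so $M_0\le CL^2$. Dividing by $M_0$ proves the theorem. ∎

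## 5. Conclusions

We have shown that a nonzero Chern number prevents the localization of charge in a disordered interacting band at infinite temperature. The mean-square displacement is unbounded and the polarizability is infinite. In the LLL, the localization length defined by the remnant imbalance diverges with system size. An MBL phase with a finite mean-square charge localization length therefore cannot exist in the model of Bhatt and Krishna, at any partial filling or any nonzero disorder.

The mechanism differs from the rare-region instability proposed for all two-dimensional systems [22]. It relies on typical long-wavelength fluctuations of the potential, it operates without interactions too, and its coefficient vanishes with the Chern number. This supports the attribution in [14] of the contrast between the two subbands to topology.

The rate we obtain is only logarithmic, and the true transport is presumably much faster. We have not proved diffusion, thermalization, Wigner–Dyson statistics or the numerical scaling $W_c\sim L^{4\text{–}5}$ of [12]. Nor do we decide whether an interacting band with zero Chern number can be many-body localized. Unscreened Coulomb interactions also remain open, because Lemma 2 needs a linear light cone.
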